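\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title[Embedded eigenvalues and Euclidean volume growth]{On embedded eigenvalues under positive Ricci curvature and Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Donnelly, the Laplacian of a complete manifold with nonnegative Ricci curvature and Euclidean volume growth has no eigenvalues, provided the curvature tensor is $O(r^{-2})$. We show that the last assumption cannot be dropped, and that the exponent $2$ cannot be lowered.

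For every $n\ge4$ we construct metrics on $\R^n$, arbitrarily close to the Euclidean one, with positive Ricci curvature, curvature tensor $O(r^{-1})$ and a square integrable eigenfunction. For every $n\ge6$ we construct an example with positive Ricci curvature, Euclidean volume growth and curvature tensor $O(r^{-2}\ln^{18}r)$.

The eigenfunctions are carried by two cusps at infinity, which are too thin to affect the growth of the volume.
\end{abstract}

\maketitle

\section{Introduction.}

Let $(M,g)$ be a complete noncompact Riemannian manifold of dimension $n$. We denote by $r$ the distance from a fixed point, by $B(r)$ the ball centred at this point, and by $\Rm$ the curvature tensor. We consider the problem
\begin{equation}\label{eq}
\Delta_g u+\lambda u=0\ \text{ on } M,\qquad u\in L_2(M),\qquad \lambda>0 .
\end{equation}
If $\Ric\ge0$, the spectrum of $-\Delta_g$ is $[0,\infty)$, see \cite{W}, so a nontrivial solution gives an embedded eigenvalue. The question whether nonnegative curvature excludes such solutions goes back to Yau \cite{Y}. It was answered affirmatively under symmetry or other additional assumptions in \cite{E}, \cite{EF}, \cite{DG}. We are concerned with the non-collapsed case of the question for the Ricci curvature:

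\textbf{Condition 1.} $\Ric\ge0$, and $\operatorname{vol}B(r)\ge cr^n$ for some $c>0$ and all $r$.

The closest earlier result is due to Donnelly \cite{D1}, see also \cite{D2}. Using an exhaustion function studied in \cite{CC}, \cite{CM}, he proved that \eqref{eq} has only the trivial solution when Condition 1 is supplemented by

\textbf{Condition 2.} $|\Rm|=O(r^{-2})$ as $r\to\infty$.

Later criteria, such as those of \cite{Ku} and \cite{IS}, also need pointwise control of the geometry of an end. In the other direction, Jitomirskaya and Liu \cite{JL} constructed rotationally symmetric manifolds with embedded eigenvalues and radial curvature $O(r^{-1})$, but their curvature changes sign. As far as we know, it has remained open whether Condition 1 alone excludes eigenvalues.

We prove that it does not. In every dimension $n\ge4$ there is a metric on $\R^n$, as close as we wish to the Euclidean one, for which \eqref{eq} has a nontrivial solution, Condition 1 holds, and
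\begin{equation}\label{res1}
\Ric>0,\qquad |\Rm|=O(r^{-1}),
\end{equation}
see Theorem \ref{main1}. In every dimension $n\ge6$ there is a manifold for which \eqref{eq} has a nontrivial solution, Condition 1 holds, and
\begin{equation}\label{res2}
\Ric>0,\qquad |\Rm|=O(r^{-2}\ln^{18}r),
\end{equation}
see Theorem \ref{main2}. Thus for $n\ge 6$ Donnelly's theorem is sharp up to a power of the logarithm. For $n=4,5$ the optimal exponent, which lies between $1$ and $2$, is not determined here. We make no claim for $n\le3$ or for nonnegative sectional curvature.

Our construction has an analogue in the work of Kamotski and Maz'ya \cite{KM} on water waves near a body which touches the free surface. They showed that a cusp, however small its volume, is a separate channel for waves, in which the problem is essentially one-dimensional. It contributes a term of its own to the multiplier identity. Moreover, a suitable choice of the waves in the cusps removes all radiation to infinity. For \eqref{eq} the multiplier identity reads
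\[
\int_M\Big\{2\langle\nabla_{\nabla u}Z,\nabla u\rangle-(\dv Z-n)\big(|\nabla u|^2-\lambda u^2\big)\Big\}=0 ,
\]
and Condition 2 serves to provide a vector field $Z$ with $\nabla Z$ close to the identity near infinity. Condition 1 gives this only in the mean. It therefore leaves room for a \emph{cusp at infinity}, that is, a channel of width $o(r)$. In \cite{KM} the cusp term has the favourable sign. Here we design the cusps, and the waves in them, so that nothing radiates into the rest of the manifold and the amplitude decays along the cusps.

Several ingredients are borrowed. Warped products $N^2dx^2+g_Y$ with nonnegative Ricci curvature and Euclidean volume growth appear in the work of Kasue and Washio \cite{KW}; we use them as waveguides. For \eqref{res1} the guided wave is damped by a ripple of von Neumann--Wigner type \cite{NW} supported in a paraboloid, in the spirit of the potentials of Ionescu and Jerison \cite{IJ} and Frank and Simon \cite{FS}. Such a ripple has curvature of order $r^{-1}$. To reach \eqref{res2} we replace it by a sequence of resonators placed inside the cusps. There we cut off one solution where another one dominates it, a device of Pli\'s \cite{P} and Meshkov \cite{Me}. The proofs below do not depend on the results of these papers.

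Section 2 treats a channel of constant width and gives a lower bound for its Ricci curvature. In Section 3 the width is allowed to grow, and we describe the wave in the resulting cusps. The eigenfunctions are constructed in Section 4. Two technical lemmas are proved in the Appendix.

\section{Channel of constant width.}

Let $d\ge3$, $k\in\{0,2\}$, $n=1+d+k$, and
\[
Y=\R^d\times S^k,\qquad M=\R\times Y .
\]
For $k=0$ the factor $S^k$, and everything related to the function $h$ below, is omitted. We write $x\in\R$, $y\in\R^d$, $\rho=|y|$ and $\langle t\rangle=(1+t^2)^{1/2}$. Given functions $f,h,\Phi$ of $\rho$, put
\begin{equation}\label{g0}
\begin{gathered}
g_0=N^2dx^2+g_Y,\qquad N=(1+\Phi_\rho^2)^{-1/2},\\
g_Y=d\rho^2+f^2g_{S^{d-1}}+h^2g_{S^2},
\end{gathered}
\end{equation}
where $g_{S^m}$ is the metric of the unit sphere. The relation between $N$ and $\Phi$ is the eikonal equation for the wave $e^{-\Phi}\sin x$ with $\lambda=1$.

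The Ricci tensor of $g_0$ is
\begin{equation}\label{ric}
\Ric_{g_0}=-N(\Delta_YN)\,dx^2+\Ric_{g_Y}-N^{-1}\operatorname{Hess}_YN .
\end{equation}
Here $\Delta_YN=N''+HN'$ with $H=(d-1)f'/f+kh'/h$, and the eigenvalues of $\Ric_{g_Y}$ are
\begin{align*}
K_\rho&=-(d-1)\frac{f''}{f}-k\frac{h''}{h},\\
K_f&=-\frac{f''}{f}+(d-2)\frac{1-f'^2}{f^2}-k\frac{f'h'}{fh},\\
K_h&=-\frac{h''}{h}+\frac{1-h'^2}{h^2}-(d-1)\frac{f'h'}{fh}.
\end{align*}

We begin with a channel of unit width. Let $\theta\in[1/2,1)$ if $k=0$, and $\theta=1/2$ if $k=2$. Define
\begin{gather*}
f_0(t)=\theta t+(1-\theta)\int_0^t\langle s\rangle^{-1/2}ds,\qquad
\Phi_0(t)=\int_0^t\big(1-\langle s\rangle^{-1/2}\big)^{1/2}ds,\\
h_0(t)=\tau\big(1+\tau h_1(t)\big).
\end{gather*}
Here $\tau>0$ is small, and $h_1$ is a fixed smooth function equal to $0$ on $[0,1]$, to $-e^{-1/(t-1)}$ on $(1,3]$, and to $t$ on $[4,\infty)$. The functions $f_0/t$, $\Phi_0/t^2$ and $\Phi_0'/t$ extend to smooth positive even functions.

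\begin{lemma}\label{model}
Let $f=f_0$, $h=h_0$, and let $\tau$ be small enough. Then $\Ric_{g_Y}>0$ and $\Delta_Y\langle t\rangle^{-1/2}<0$. Moreover, $t^2K_f$ and $t^2K_h$ have positive limits as $t\to\infty$.
\end{lemma}

\begin{proof}
We have $-f_0''/f_0>0$ on $[0,\infty)$, $\theta<f_0'\le1$ and $tf_0'\le f_0$. For $k=0$ this gives the assertions on the curvature.

Let $k=2$. On every fixed interval, $h_0'/h_0$ and $h_0''/h_0$ are $O(\tau)$, and they vanish for $t\le1$. For $t\ge4$ we have $h_0''=0$ and $0<h_0'/h_0<1/t$. Hence $K_\rho>0$. Also, for $t\ge4$,
\[
t^2K_f\ge(d-2)\,t^2f_0^{-2}(1-f_0'^2)-2 .
\]
The right-hand side does not depend on $\tau$, and both sides tend to $3(d-2)-2>0$. So $K_f>0$ everywhere for small $\tau$. Finally, $h_0^2K_h=1+O(\tau^3)$ uniformly in $t$, and $t^2K_h\to\tau^{-4}-d$.

Next,
\[
(4tf_0'-3f_0)'=\theta+(1-\theta)\langle t\rangle^{-1/2}\big(1-2t^2\langle t\rangle^{-2}\big)>0 ,
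\]
so $tf_0'/f_0>3/4$. Since $h_0'\ge0$ outside $[1,4]$, we get $tH>3/2$ for small $\tau$. Therefore
\[
\Delta_Y\langle t\rangle^{-1/2}=-\tfrac12\langle t\rangle^{-5/2}\big(1+tH-\tfrac52t^2\langle t\rangle^{-2}\big)<0. \qedhere
\]
\end{proof}

Fix such a $\tau$, and a smooth nonincreasing function $\chi$ with $\chi(t)=1$ for $t\le1$ and $\chi(t)=0$ for $t\ge2$. We now dilate the channel to a large width $\ell$ and attach it to an exterior which does not depend on $\ell$. Put
\[
\chi_1=\chi(\rho/\ell),\qquad \chi_2=\chi\big(\rho/(\ell\ln^6\ell)\big),
\]
and, for $0<\ve\le1$,
\begin{equation}\label{prof}
\begin{aligned}
f&=\theta\rho+\chi_2\big(\ell f_0(\rho/\ell)-\theta\rho\big)+(1-\chi_1)\frac{\rho}{\ln\rho},\\
h&=\tau^2\rho+\chi_2\big(\ell h_0(\rho/\ell)-\tau^2\rho\big),\\
\Phi&=\ve\Big\{\rho+\chi_2\big(\ell\Phi_0(\rho/\ell)-\rho\big)-(1-\chi_1)\frac{\rho}{\ln\rho}\Big\}.
\end{aligned}
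\end{equation}
The Ricci curvature will be measured with the weights
\[
R=(\ell^2+\rho^2)^{1/2},\qquad w=(\ell/R)^{1/2}+\ln^{-2}R .
\]

\begin{lemma}\label{frozen}
For every sufficiently small $\ve$ there is $c>0$ such that, for all large $\ell$, the metric \eqref{g0}, \eqref{prof} satisfies $\Ric_{g_0}\ge cwR^{-2}g_0$.
\end{lemma}

\begin{proof}
Consider first the region $\rho\ge T\ell$. In this proof $o(1)$ denotes a quantity which is arbitrarily small, uniformly in $\rho$ and $\ve$, when $T$ and $\ell$ are large. Put $w_1=(\ell/\rho)^{1/2}$ and $w_2=\ln^{-2}\rho$, so that $w=(w_1+w_2)(1+o(1))$.

The $j$-th derivatives of the three differences multiplied by $\chi_2$ in \eqref{prof} are $O(w_1\rho^{1-j})$. Also, $w_1=o(w_2)$ wherever $\chi_2\ne1$. Hence
\begin{gather*}
f/\rho,\ f'=\theta+o(1),\qquad h/\rho,\ h'=\tau^2+o(1),\qquad \Phi'=\ve(1+o(1)),\\
-\rho f''=\tfrac{1-\theta}{2}w_1+w_2+o(w),\qquad \rho h''=o(w),\\
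\rho\Phi''=\ve\big(\tfrac14w_1+w_2+o(w)\big),\qquad
\rho^2\Phi'''=-\ve\big(\tfrac38w_1+w_2+o(w)\big).
\end{gather*}
Thus $K_\rho\ge cw\rho^{-2}$, while $\rho^2K_f$ and $\rho^2K_h$ are close to the limits in Lemma \ref{model}. Further,
\[
N'=-N^3\Phi'\Phi'',\qquad N''=-N^3\Phi'\Phi'''+O(\Phi''^2),\qquad \rho H=n-2+o(1).
\]
Since $n-2\ge2$, we obtain
\[
-\rho^2\Delta_YN\ge\ve^2N^3\big(\tfrac18w_1+w_2+o(w)\big),\qquad
|\operatorname{Hess}_YN|\le C\ve^2w\rho^{-2}.
\]
Fix $T$ large. By \eqref{ric} the assertion holds in this region for small $\ve$ and large $\ell$.

In the region $\rho\le T\ell$ we use the variables $x/\ell$, $y/\ell$. As $\ell\to\infty$, the metric $\ell^{-2}g_0$ converges in $C^\infty$ to the metric \eqref{g0} built from $f_0$, $h_0$ and $\ve\Phi_0$. For the limit metric,
\[
N=1+\tfrac12\ve^2\big(\langle t\rangle^{-1/2}-1\big)+O(\ve^4)\quad\text{in } C^2(\{t\le T\}).
\]
By \eqref{ric} and Lemma \ref{model}, its Ricci curvature is positive on $\{t\le T\}$ for small $\ve$.
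\end{proof}

For $k=2$ we shall also need the function
\begin{equation}\label{Psi}
\Psi_0(t)=\int_0^t\big(\tau^2h_0(s)^{-2}-1\big)^{1/2}ds,\qquad 0\le t\le3 .
\end{equation}
By the choice of $h_1$, it is smooth, vanishes on $[0,1]$ and increases strictly on $[1,3]$. From now on $\ve$ is fixed so that Lemma \ref{frozen} applies and, if $k=2$,
\begin{equation}\label{eps}
6\ve\le\min\{1,\Psi_0(2)\}.
\end{equation}

\section{Cusps at infinity}

Let $L$ be a large parameter and $X=(L^2+x^2)^{1/2}$. Below, constants do not depend on $L$ unless this is indicated, and $o(1)$ refers to $L\to\infty$, uniformly on $M$. We write $F\asymp G$ if $cG\le F\le CG$.

Let the width be a smooth function $\ell=\ell(x)$, depending on $L$, such that
\begin{equation}\label{width}
1/\ell=o(1),\qquad \ell\ln^9\ell\le CX,\qquad |\ell^{(j)}|\le C_j\ell X^{-j},\quad j\ge1 .
\end{equation}
We substitute it into all the formulae of Section 2, so that $f,h,\Phi,N,R,w$ become functions of $(x,\rho)$. The first four depend on $x$ only in the set
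\[
\mathcal C=\{\rho\le2\ell\ln^6\ell\},
\]
whose two ends are the cusps. By \eqref{width},
\begin{equation}\label{slow}
R/X\le C\ln^{-3}\ell=o(w)\quad\text{in }\mathcal C .
\end{equation}

We use three classes of smooth functions on $\R^{1+d}$. Derivatives are taken in the Cartesian variables $(x,y)$, and each estimate is required for every order of differentiation. For a weight $m$, we write $F\in S(m)$ if
\[
|\partial_x^j\partial_y^\alpha F|\le C_{j\alpha}\,mX^{-j}R^{-|\alpha|},\qquad\text{and }\partial_xF=0\text{ outside }\mathcal C .
\]
We call $F$ \emph{tame}, respectively \emph{negligible}, if
\[
|\partial_{x,y}^\alpha F|\le C_\alpha R^{-\min(|\alpha|,2)},\quad\text{respectively}\quad
|\partial_{x,y}^\alpha F|\le o(1)\,wR^{-\min(|\alpha|,2)} .
\]
The following rules are consequences of the Leibniz formula, \eqref{slow} and the relation $R^{-1}=o(w)$.
\begin{itemize}
\item[(i)] Negligible functions are tame. They remain negligible after differentiation, multiplication by tame functions, and substitution into a fixed smooth function of several variables which vanishes at the origin.
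\item[(ii)] Functions in $S(1)$ are tame. Functions in $S(R^{-1})$ are negligible, and so are functions in $S(R/X)$ which vanish outside $\mathcal C$.
\end{itemize}

Let $G=d\rho^2+f^2g_{S^{d-1}}$. It is seen from \eqref{prof} that the Cartesian components of $G$ belong to $S(1)$, and that
\begin{equation}\label{classes}
N,\ f/\rho\in S(1),\qquad h\in S(R),\qquad \Phi/\rho^2,\ \Phi_\rho/\rho\in S(R^{-1}).
\end{equation}
Each of these five functions is positive and comparable with its weight. There is no singularity on the axis $\rho=0$, because for $\rho\le\ell$ each of them is a power of $\ell$ times a fixed smooth function of $y/\ell$.

A metric $g=\bar g+\bar h^2g_{S^2}$ on $M$, with $\bar g$ and $\bar h$ defined on $\R^{1+d}$, will be called \emph{admissible} if $\bar h/h-1$ and the Cartesian components of $\bar g-N^2dx^2-G$ are negligible.

\begin{lemma}\label{adm}
For large $L$ an admissible metric is complete, satisfies Condition 1, and
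\[
\Ric_g\ge cwR^{-2}g,\qquad |\Rm_g|\le CR^{-2}.
\]
\end{lemma}

\begin{proof}
In an orthonormal frame, the curvature of $g$ is a sum of terms of three kinds: second derivatives of $\bar g$ or $\ln\bar h$, products of two first derivatives of these, and $\bar h^{-2}$. The coefficients are smooth functions of $\bar g$. This gives the second estimate.

At a point $(x_0,y_0)$, compare $g$ with the metric of Section 2 of constant width $\ell(x_0)$. By admissibility, \eqref{classes} and \eqref{slow}, the derivatives of order $j\le2$ of $\bar g$ and $\ln\bar h$ for the two metrics differ at this point by $o(wR^{-j})$. So the Ricci tensors differ by $o(wR^{-2})$, and Lemma \ref{frozen} gives the first estimate.

Finally, $g\asymp dx^2+|dy|^2+R^2g_{S^2}$ and $\rho\le R\le C(X+\rho)$. Hence $g$ is complete, $r\asymp|x|+\rho$ near infinity, and $\operatorname{vol}B(r)\ge cr^{1+d+k}$ for large $r$.
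\end{proof}

Next we describe the wave in the cusps. A smooth function on $\R^{1+d}$ is called \emph{radial} if it depends only on $x$ and $\rho$. The wave will travel along the level sets of $\Phi$, that is, along the vector field
\[
D=\partial_x+\beta\,y\cdot\nabla_y,\qquad
\beta=-\frac{\Phi_x}{\rho\Phi_\rho}=-\frac{\partial_x(\Phi/\rho^2)}{\Phi_\rho/\rho}.
\]
Thus $Dx=1$ and $D\Phi=0$. The function $\beta$ belongs to $S(X^{-1})$ and vanishes outside $\mathcal C$, so $\beta y$ is negligible. Put
\[
v=N(f/\rho)^{d-1}h^k,\qquad J=(\Phi/\rho^2)^{d/2-1}\,\Phi_\rho/\rho,\qquad a=N(J/v)^{1/2}.
\]
Here $v$ is the volume density of $g_0$. Since
\[
J\rho^{d-1}=\tfrac2d\,\partial_\rho\Phi^{d/2},\qquad \beta\rho\,J\rho^{d-1}=-\tfrac2d\,\partial_x\Phi^{d/2},
\]
we have, with the Euclidean divergence in $\R^{1+d}$,
\begin{equation}\label{flux}
\dv(JD)=0,\qquad \int_{\R^d}Je^{-\Phi}dy=|S^{d-1}|\,\Gamma(d/2).
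\end{equation}
The factor $a$ normalises the flux through a cross-section. It is the counterpart of the factor $|x_1|^{-1/2}$ in the cusp waves of \cite{KM}.

For a radial function $p$, define an operator on radial functions by
\begin{equation}\label{Lp}
\mathcal L_pU=v^{-1}\dv\big(vN^{-2}(DU)D\big)+v^{-1}\dv_y\big(pv\nabla_yU\big).
\end{equation}

\begin{lemma}\label{wave}
Let $b$ be a radial function with negligible first derivatives, and let $A=ae^{-\Phi-b}$. There are negligible radial functions $E_1,E_2$ such that, for every radial $p$,
\begin{equation}\label{waveeq}
\mathcal L_p(A\sin x)=-q_pA\sin x-2N^{-2}A\,(Db)\cos x,
\end{equation}
where
\[
q_p=1+E_1-(p-1)(\Phi_\rho^2+E_2)-\nabla_yp\cdot\nabla_y\ln A .
\]
If $p-1$ is negligible, then so is $q_p-1$. Moreover,
\begin{equation}\label{L2}
\int_{\R^d}A^2v\,dy\le C\sup_y e^{-\Phi-2b}.
\end{equation}
\end{lemma}

\begin{proof}
Since $vN^{-2}=Ja^{-2}$, it follows from \eqref{flux} that the first term in \eqref{Lp} equals $N^{-2}a^2D(a^{-2}DU)$. For $U=ae^{-\Phi}V$ this is
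\[
N^{-2}ae^{-\Phi}\big(D^2V-aD^2(a^{-1})V\big).
\]
Taking $V=e^{-b}\sin x$, we obtain
\[
N^{-2}A\big((E-1)\sin x-2(Db)\cos x\big),
\]
where
\[
E=(Db)^2-D^2b-(D\ln a)^2+D^2\ln a .
\]
The first derivatives of $\ln a$ and $\ln v$ are negligible by \eqref{classes} and (ii). Hence $E$ is negligible.

Further, $\nabla_y\ln A+\nabla_y\Phi$ is negligible, $\nabla_y\Phi\in S(1)$, and $\dv_y\nabla_y\Phi\in S(R^{-1})$. Therefore
\[
v^{-1}\dv_y(v\nabla_yA)=(\Phi_\rho^2+E_2)A
\]
with negligible $E_2$. As $N^{-2}=1+\Phi_\rho^2$, we arrive at \eqref{waveeq} with $E_1=-N^{-2}E-E_2$. The assertion on $q_p$ follows from (i). Estimate \eqref{L2} follows from \eqref{flux}, because $A^2v=N^2Je^{-2\Phi-2b}$.
\end{proof}

The next lemma turns $q^{-1}\mathcal L_p$ into a Laplacian. Its proof is given in the Appendix.

\begin{lemma}\label{metric}
Let $p,q,\mu$ be radial functions such that $p-1$, $q-1$, $\mu-1$ are negligible and
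\begin{equation}\label{axis}
p^d=q^{d-1}\mu^{2k}\quad\text{for }\rho=0 .
\end{equation}
Then for large $L$ there is an admissible metric $g$, with volume density $qv$, such that
\begin{equation}\label{lap}
\Delta_g=q^{-1}\mathcal L_p+(\mu h)^{-2}\Delta_{S^2}
\end{equation}
on functions which depend on $y$ only through $\rho$.
\end{lemma}

Condition \eqref{axis} can be met by solving an algebraic equation, since $q_p=1+E_1-(p-1)E_2$ on the axis. Indeed, by the implicit function theorem there is a smooth function $P(e_1,e_2,e_3)$, defined near the origin, such that $P(0)=1$ and
\begin{equation}\label{P}
P^d=Q^{d-1}(1+e_3/Q)^{-k},\qquad\text{where }Q=1+e_1-(P-1)e_2 .
\end{equation}

\section{Eigenfunctions and the decay of curvature}

To deduce from \eqref{L2} that $A\sin x$ is square integrable, we let $b$ grow along the axis. This produces the last term in \eqref{waveeq}, which does not vanish on the nodal set of the wave. We remove it in two different ways. The first is to make $Db$ divisible by $\sin x$.

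\begin{theorem}\label{main1}
Let $n\ge4$, $\eta>0$, and let $j$ be a positive integer. There is a smooth complete metric $g$ on $\R^n$ which satisfies Condition 1 and \eqref{res1}, whose Cartesian components differ from the Euclidean ones by less than $\eta$ in $C^j(\R^n)$, and for which \eqref{eq} with $\lambda=1$ has a nontrivial solution.
\end{theorem}

\begin{proof}
Take $k=0$, $d=n-1$ and $\ell=L^{-1/4}X^{1/2}$. Then \eqref{width} holds, and $X^{-1}=o(\ell^{-2})$. Since $w\asymp1$ and $R\asymp\ell$ for $\rho\le2\ell$, we have one more rule:
\begin{itemize}
\item[(iii)] A function supported in $\{\rho\le2\ell\}$ is negligible if it is $O(X^{-1})$ together with all its derivatives.
\end{itemize}
Define
\[
b_0=4\chi_1\ln\frac{\ell^2}{\ell^{3/2}+\rho^2},\qquad b=b_0-\tfrac12(Db_0)\sin2x .
\]
The logarithm is bounded where $\chi_1$ is not constant. Hence
\[
|\partial^\alpha\nabla_yb_0|\le C_\alpha\ell^{-3(|\alpha|+1)/4},
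\]
and $\nabla_yb_0$ is negligible. The function $y\cdot\nabla_yb_0$ is bounded with all its derivatives, and $\partial_xb_0$ is $O(X^{-1})$ with all its derivatives. So (iii) applies to $\partial_xb_0$, $Db_0$, $D^2b_0$, and to their products with trigonometric polynomials in $x$. In particular, $b$ satisfies the assumption of Lemma \ref{wave}. Moreover,
\[
Db=\big(2(Db_0)\sin x-(D^2b_0)\cos x\big)\sin x .
\]
Therefore $u=A\sin x$ satisfies $\mathcal L_pu=-(q_p+E_0)u$, with the negligible function
\[
E_0=2N^{-2}\big(2(Db_0)\sin x-(D^2b_0)\cos x\big)\cos x .
\]
Take $p=P(E_1+E_0,E_2,0)$, $q=q_p+E_0$ and $\mu=1$. Then \eqref{axis} holds by \eqref{P}, and Lemma \ref{metric} gives an admissible metric with $\Delta_gu+u=0$.

For $\rho\le\ell^{3/4}$ we have $b\ge2\ln\ell-C$. For $\rho\ge\ell^{3/4}$ we have $b\ge-C$ and $\Phi\ge c\ell^{1/2}$. Thus the right-hand side of \eqref{L2} is at most $C\ell^{-4}=CLX^{-2}$, and $u\in L_2(M)$.

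Near infinity $R^2\ge c(L)\,r$, so Lemma \ref{adm} gives Condition 1 and \eqref{res1}. Finally,
\[
\theta\le f/\rho\le1+o(1),\qquad 0\le\Phi_\rho\le\ve+o(1),
\]
and the derivatives of the components of $g$ are $O(R^{-1})=o(1)$. It remains to choose $\theta$ close to $1$, then $\ve$ small, and then $L$ large.
\end{proof}

The second way is to add another wave, much larger than $A\sin x$ on the support of $Db$. The error then becomes very small relative to the solution. It is removed by the following lemma, which is also proved in the Appendix.

\begin{lemma}\label{fix}
There are positive constants $\eta_n$ and $C_n$ with the following property. Let $u$ be a smooth real function on an $n$-dimensional Riemannian manifold $(M,g)$, and let $F=\Delta_gu+u$. Suppose that for each point of $\supp F$ there are numbers $\Lambda>0$, $t\in(0,1]$ and $\eta\in(0,\eta_n]$ such that, at this point,
\[
|\nabla^ju|\le\Lambda\ \ (0\le j\le5),\qquad |\nabla u|\ge t\Lambda,\qquad
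|\nabla^jF|\le\eta t^6\Lambda\ \ (0\le j\le4).
\]
Then there are a smooth metric $\tilde g$ and a smooth function $\tilde u$, equal to $g$ and $u$ outside $\supp F$, such that $\Delta_{\tilde g}\tilde u+\tilde u=0$. At each point of $\supp F$,
\[
|\tilde u-u|\le|u|/2,\qquad |\nabla^j(\tilde g-g)|\le C_n\eta\ \ (0\le j\le2).
\]
\end{lemma}

\begin{theorem}\label{main2}
Let $n\ge6$. There is a smooth complete metric on $\R^{n-2}\times S^2$ which satisfies Condition 1 and \eqref{res2}, and for which \eqref{eq} with $\lambda=1$ has a nontrivial solution.
\end{theorem}

\begin{proof}
Take $k=2$ and $d=n-3$. The constants below depend neither on $L$ nor on the index $i$.

\emph{1. The width.} For $i\ge0$ put
\[
x_i=7^iL,\qquad m_i=\lfloor x_i\ln^{-9}x_i\rfloor,\qquad \lambda_i=m_i(m_i+1),\qquad \ell_i=\tau^{-1}\lambda_i^{1/2}.
\]
Let $\ell=\ell_0$ for $|x|\le x_0$, and $\ell=\ell_i$ for $x_i\le|x|\le6x_i$. For $6x_i\le|x|\le7x_i$ let
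\[
\ell=\ell_{i+1}-(\ell_{i+1}-\ell_i)\,\chi(|x|/x_i-5).
\]
Then $\ell\asymp X\ln^{-9}X$, and \eqref{width} holds. In the boxes
\[
\Pi_i=\{x_i\le|x|\le6x_i,\ \rho\le3\ell_i\},\qquad i\ge1,
\]
the functions $\Phi,N,v,a$ do not depend on $x$, and $D=\partial_x$. Also $w\asymp1$ and $R\asymp\ell_i$ there.

\emph{2. The guided wave.} Put $\kappa=n+15$, $\delta=\ve\Phi_0(1)/2$ and
\[
b_i=\kappa\,(\ln x_i)\,\chi\big(\Phi/(\delta\ell_i)\big),\qquad i\ge0 .
\]
Let $b=b_0$ for $|x|\le3x_1$, and $b=b_i$ for $4x_i\le|x|\le3x_{i+1}$, $i\ge1$. On the remaining intervals $3x_i\le|x|\le4x_i$ let
\[
b=b_i+(b_{i-1}-b_i)\,\chi(|x|/x_i-2).
\]
By the choice of $\delta$, the function $b$ is supported in $\{\rho\le\ell\}$. It belongs to $S(\ln X)$, so its first derivatives are negligible and Lemma \ref{wave} applies. Since $D\Phi=0$, the function $Db$ is supported in the union of the sets
\[
U_i=\{3x_i\le|x|\le4x_i,\ \rho\le\ell_i\},\qquad i\ge1 .
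\]
We have $b\ge0$, and at every point either $b\ge\kappa\ln X-C$ or $\Phi\ge c\ell$. Hence $e^{-\Phi-b}\le CX^{-\kappa}$, and $A$ is square integrable by \eqref{L2}. In $\Pi_i$ we also have $b\le\kappa\ln x_i$ and $a\asymp\ell_i^{-d/4-1}$. Thus
\begin{equation}\label{Abox}
cA_ie^{-\Phi}\le A\le CA_i\quad\text{in }\Pi_i,\qquad\text{where }A_i=\ell_i^{-d/4-1}x_i^{-\kappa}.
\end{equation}

\emph{3. The resonators.} Let $\vartheta$ be the polar angle on $S^2$. Let $Y_i$ be the Legendre polynomial of degree $m_i$ in $\cos\vartheta$, so that $\Delta_{S^2}Y_i=-\lambda_iY_i$ and $Y_i=1$ at $\vartheta=0$. We shall use the bounds
\begin{equation}\label{leg}
c\,m_i^{-2}\le\mathcal E:=Y_i^2+\lambda_i^{-1}(\partial_\vartheta Y_i)^2\le1 .
\end{equation}
To check them, note that $\mathcal E$ is symmetric about $\vartheta=\pi/2$, and that on $(0,\pi/2)$
\[
\mathcal E'=-2\lambda_i^{-1}(\partial_\vartheta Y_i)^2\cot\vartheta\le0,\qquad
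(\mathcal E\sin^2\vartheta)'=Y_i^2\sin2\vartheta\ge0 .
\]
The first inequality gives $\mathcal E\le1$. Consequently $Y_i\ge1/2$ at $\vartheta_0=\lambda_i^{-1/2}/2$, and the two inequalities give $\mathcal E\ge\mathcal E(\pi/2)\ge\frac14\sin^2\vartheta_0$.

Fix a smooth function $\gamma\ge0$ which vanishes on $[3,4]$ and equals $1$ outside $(5/2,9/2)$. In $\Pi_i$ put
\begin{gather*}
B_i=A_ie^{\alpha_i(x)-\Psi_i(\rho)},\\
\alpha_i=15\ln|x|-\ell_i\gamma(|x|/x_i),\qquad \Psi_i=\ell_i\Psi_0(\rho/\ell_i).
\end{gather*}
By \eqref{Psi} and \eqref{Lp}, we have in $\Pi_i$
\begin{gather}
\lambda_ih^{-2}=1+\Psi_i'^2,\label{eik2}\\
\frac{\mathcal L_pB_i}{B_i}=N^{-2}(\alpha_i''+\alpha_i'^2)+p\Psi_i'^2-v^{-1}\dv_y(pv\nabla_y\Psi_i).\label{LB}
\end{gather}
Let $\xi_i$ be the product of fixed smooth cut-off functions of $|x|/x_i$ and $\rho/\ell_i$, supported in the interior of $\Pi_i$ and equal to $1$ on
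\[
\Pi_i'=\{2x_i\le|x|\le5x_i,\ \rho\le5\ell_i/2\}.
\]
Since $|\alpha_i^{(j)}|\le C_j\ell_ix_i^{-j}$ for $j\ge1$, the function $E_3=\sum_i\xi_i(\alpha_i''+\alpha_i'^2)$ is negligible. Define, in this order,
\begin{gather*}
p=P(E_1,E_2,E_3),\qquad q=q_p,\\
\mu^{-2}=1+\sum_{i\ge1}\frac{\xi_i}{1+\Psi_i'^2}\Big(\frac{\mathcal L_pB_i}{qB_i}-\Psi_i'^2\Big).
\end{gather*}
The functions $p-1$ and $q-1$ are negligible. So is $\mu-1$, by \eqref{LB}, because $\nabla_y\Psi_i$ satisfies the estimates of $S(1)$ in $\Pi_i$.

On the axis $N=1$, and $\Psi_i$ vanishes near the axis. Hence $\mu^{-2}=1+E_3/q$ on the axis, and \eqref{P} gives \eqref{axis}. Let $g$ be the admissible metric of Lemma \ref{metric}. From \eqref{lap}, \eqref{waveeq} and \eqref{eik2} we obtain
\begin{equation}\label{two}
\begin{aligned}
(\Delta_g+1)(A\sin x)&=-2q^{-1}N^{-2}A\,(Db)\cos x&&\text{on }M,\\
(\Delta_g+1)(B_iY_i)&=0&&\text{on }\Pi_i'\times S^2 .
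\end{aligned}
\end{equation}

\emph{4. Gluing.} Choose two intervals of length $1$ in $[2x_i,5x_i]$, centred at multiples of $\pi$, one within distance $5$ of each endpoint. Let $\zeta_i$ be the product of $\chi(\rho-2\ell_i+1)$ with a function of $|x|$ which rises from $0$ to $1$ on the first interval and falls back to $0$ on the second. We take it with uniformly bounded derivatives. Put
\[
u=A\sin x+\sum_{i\ge1}\zeta_iB_iY_i,\qquad F=\Delta_gu+u .
\]
We have $B_i\le Cx_i^{15-\kappa}=Cx_i^{-n}$, and the volume of $\Pi_i\times S^2$ is at most $Cx_i^n$. Hence $u\in L_2(M)$. By \eqref{two}, the error $F$ is supported over the sets $U_i$ and $V_i=\supp\nabla\zeta_i$, which are disjoint.

Let us verify the assumptions of Lemma \ref{fix}. Over $\Pi_i$ the metric $g$ is uniformly equivalent to $dx^2+|dy|^2+\lambda_ig_{S^2}$, and has bounded derivatives with respect to this product metric. All covariant derivatives of $Y_i$ are bounded there, by \eqref{leg} and interior elliptic estimates. The covariant derivatives of $A$ and $B_i$ are $O(A)$ and $O(B_i)$ respectively.

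Over $U_i$ we have $\zeta_i=1$ and $B_i=A_i|x|^{15}$. By \eqref{leg},
\[
|\nabla(B_iY_i)|\ge cB_i\big(x_i^{-1}|Y_i|+\lambda_i^{-1/2}|\partial_\vartheta Y_i|\big)\ge cA_ix_i^{13}.
\]
By \eqref{Abox} and \eqref{two}, the functions $A\sin x$ and $F$ are $O(A_i)$ together with their derivatives. So the assumptions hold with
\[
\Lambda=CA_ix_i^{15},\qquad t=cx_i^{-2},\qquad \eta=Cx_i^{-3}.
\]

At a point of $V_i$, either $\gamma(|x|/x_i)=1$ and $|\cos x|\ge1/2$, or $\rho\ge2\ell_i$. Since $\Phi\le3\ve\ell_i$ in $\Pi_i$, in both cases \eqref{eps} and \eqref{Abox} give
\[
B_i/A\le Cx_i^{15}\exp\big(\Phi-\Psi_i-\ell_i\gamma\big)\le Ce^{-c\ell_i}.
\]
Moreover,
\[
\partial_x(A\sin x)=A\big(\cos x+o(1)\big),\qquad
\partial_\rho(A\sin x)=-A\big(\Phi_\rho\sin x+o(1)\big),
\]
and $\Phi_\rho\ge c$ for $\rho\ge2\ell_i$. Hence $|\nabla u|\ge cA$ in both cases. So the assumptions hold with $\Lambda=CA$, $t=c$ and $\eta=Ce^{-c\ell_i}$.

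For large $L$, Lemma \ref{fix} now gives a metric $\tilde g$ and a nontrivial square integrable solution of $\Delta_{\tilde g}\tilde u+\tilde u=0$. The difference $\tilde g-g$ is supported over the boxes $\Pi_i$, where it is $O(x_i^{-3})=o(wR^{-2})$ in $C^2$. Therefore the conclusions of Lemma \ref{adm} remain true for $\tilde g$. Since $R\ge cr\ln^{-9}r$ near infinity, they give Condition 1 and \eqref{res2}.
\end{proof}

\begin{rem}
In Theorem \ref{main1}, the ratio of $\operatorname{vol}B(r)$ to the volume of the Euclidean ball of radius $r$ can be made arbitrarily close to $1$, uniformly in $r$. So almost maximal volume growth is no substitute for Condition 2.
\end{rem}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{metric}]
Define $s>0$ by $s^{d-1}=p^{1/2}\mu^{-k}$. For $\rho>0$ put
\[
g=qN^2dx^2+\frac qp\,(d\rho-\beta\rho\,dx)^2+s^2f^2g_{S^{d-1}}+\mu^2h^2g_{S^2}.
\]
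The volume density of $g$ is $qp^{-1/2}s^{d-1}\mu^kv=qv$. For a radial function $U$,
\[
|\nabla U|_g^2=q^{-1}\big(N^{-2}(DU)^2+pU_\rho^2\big).
\]
These two formulae give \eqref{lap}.

It remains to prove that $g$ is smooth and admissible. Put $\omega_i=dy_i-\beta y_i\,dx$ and $W=q/p-s^2$. Then
\[
g=qN^2dx^2+\sum_{i,l}\Big(s^2G_{il}+W\frac{y_iy_l}{\rho^2}\Big)\omega_i\omega_l+\mu^2h^2g_{S^2}.
\]
The functions $s-1$, $\beta y$ and $W$ are negligible, so only $Wy_iy_l/\rho^2$ needs attention. By \eqref{axis}, $W$ vanishes on the axis. As $W$ is smooth and radial, $W/\rho^2$ is smooth. For $\rho\ge\ell$ the factor $y_iy_l/\rho^2$ satisfies the tame estimates, and rule (i) applies.

Let $\rho\le\ell$. Fix $j\ge0$ and a multi-index $\alpha$, and put $m=|\alpha|$. Let $T$ be the Taylor polynomial of degree $m-1$ of $\partial_x^jW(x,\cdot)$ at $y=0$, with $T=0$ if $m=0$. It is a polynomial in $\rho^2$ without constant term. Hence $Ty_iy_l/\rho^2$ is a polynomial of degree less than $m$, and is annihilated by $\partial_y^\alpha$. Applying Taylor's and Leibniz's formulae to the remainder, we get
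\[
\big|\partial_x^j\partial_y^\alpha(Wy_iy_l/\rho^2)(x,y)\big|\le C\sup_{|y'|\le\ell}\big|\partial_x^j\nabla_y^mW(x,y')\big| .
\]
Since $w\asymp1$ and $R\asymp\ell$ on this ball, the required estimate follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fix}]
The gradient of $u$ does not vanish on $\supp F$. So the function $\sigma=F/(2|\nabla u|^2)$, extended by zero, is smooth. Put $\tilde u=u-\sigma u^2$. Since $2\sigma|\nabla u|^2=F$, we have
\[
\Delta_g\tilde u+\tilde u=-u\big(u\Delta_g\sigma+4\langle\nabla\sigma,\nabla u\rangle+2\sigma\Delta_gu+\sigma u\big).
\]
In other words, $\Delta_g\tilde u=-Q\tilde u$, where
\[
Q=1+\frac{u\Delta_g\sigma+4\langle\nabla\sigma,\nabla u\rangle+2\sigma\Delta_gu+\sigma u}{1-\sigma u}.
\]

Neither $\sigma u$ nor $Q$ changes when $u$ is multiplied by a constant. Hence, in estimating them at a point of $\supp F$, we may assume that $\Lambda=1$. Then $|\nabla^j(|\nabla u|^{-2})|\le Ct^{-2-j}$, and so
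\[
|\nabla^j\sigma|\le C\eta t^{4-j},\qquad 0\le j\le4 .
\]
If $\eta_n$ is small, it follows that $|\sigma u|\le1/2$, $|\nabla\tilde u|\ge t/2$ and $Q\ge1/2$. With $\nu=d\tilde u/|d\tilde u|$ we also obtain
\begin{equation}\label{Qnu}
|\nabla^j(Q-1)|\le C\eta t^{2-j},\qquad |\nabla^j\nu|\le Ct^{-j},\qquad 0\le j\le2 .
\end{equation}

Define $\tilde g=g$ outside $\supp F$, and near $\supp F$ put
\[
\tilde g=Q\,\nu\otimes\nu+Q^{1/(n-1)}(g-\nu\otimes\nu).
\]
The two definitions agree, because $Q=1$ outside $\supp F$. The estimate for $\tilde g-g$ follows from \eqref{Qnu}. The volume form of $\tilde g$ is $Q$ times that of $g$, and the $\tilde g$-gradient of $\tilde u$ is $Q^{-1}\nabla\tilde u$. Therefore
\[
\Delta_{\tilde g}\tilde u=Q^{-1}\Delta_g\tilde u=-\tilde u . \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{CC} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

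\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Large scale behavior of kernels of Schr\"odinger operators}, Amer. J. Math. 119 (1997), 1355--1398.

\bibitem{D1} H. Donnelly, \emph{Exhaustion functions and the spectrum of Riemannian manifolds}, Indiana Univ. Math. J. 46 (1997), 505--527.

\bibitem{D2} H. Donnelly, \emph{Spectrum of the Laplacian on asymptotically Euclidean spaces}, Michigan Math. J. 46 (1999), 101--111.

\bibitem{DG} H. Donnelly, N. Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. 293 (1992), 143--161.

\bibitem{E} J. F. Escobar, \emph{On the spectrum of the Laplacian on complete Riemannian manifolds}, Comm. Partial Differential Equations 11 (1986), 63--85.

\bibitem{EF} J. F. Escobar, A. Freire, \emph{The spectrum of the Laplacian of manifolds of positive curvature}, Duke Math. J. 65 (1992), 1--21.

\bibitem{FS} R. L. Frank, B. Simon, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. II}, J. Spectr. Theory 7 (2017), 633--658.

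\bibitem{IJ} A. D. Ionescu, D. Jerison, \emph{On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct. Anal. 13 (2003), 1029--1081.

\bibitem{IS} K. Ito, E. Skibsted, \emph{Absence of embedded eigenvalues for Riemannian Laplacians}, arXiv:1109.1928.

\bibitem{JL} S. Jitomirskaya, W. Liu, \emph{Noncompact complete Riemannian manifolds with dense eigenvalues embedded in the essential spectrum of the Laplacian}, arXiv:1805.01072.

\bibitem{KM} I. V. Kamotski, V. G. Maz'ya, \emph{On linear water wave problem in the presence of a critically submerged body}, arXiv preprint, February 2012.

\bibitem{KW} A. Kasue, T. Washio, \emph{Growth of equivariant harmonic maps and harmonic morphisms}, Osaka J. Math. 27 (1990), 899--928.

\bibitem{Ku} H. Kumura, \emph{The radial curvature of an end that makes eigenvalues vanish in the essential spectrum II}, arXiv:0905.1451.

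\bibitem{Me} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR-Sb. 72 (1992), 343--361.

\bibitem{NW} J. von Neumann, E. Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. 30 (1929), 465--467.

\bibitem{P} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem{W} J. Wang, \emph{The spectrum of the Laplacian on a manifold of nonnegative Ricci curvature}, Math. Res. Lett. 4 (1997), 473--479.

\bibitem{Y} S.-T. Yau, \emph{Nonlinear analysis in geometry}, Enseign. Math. 33 (1987), 109--158.

\end{thebibliography}

\end{document}
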